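\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{note}{Note}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\CP{{\mathbb{CP}}}
\def\M{{\mathbf M}}
\def\HH{{\mathcal H}}
\def\p{\partial}
\def\we{\wedge}
\def\eps{\varepsilon}
\def\res{\mathbin{\llcorner}}
\def\cur#1{[\![#1]\!]}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Conical Boundary Singularities of\\ Area-Minimizing Currents in Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A closed oriented submanifold $\Gamma\subset\R^n$ of dimension $m-1$ bounds an
integral $m$-current $T$ of least mass. The behaviour of $T$ near a point of
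$\Gamma$ is studied through its tangent cones, which are area-minimizing cones
whose boundary is a linear subspace of multiplicity one. The obvious cones of
this kind are a half-space, and the sum of a half-space and a cone without
boundary. We say that such a cone \emph{splits}. The definitions, and the facts
that we need about currents, are collected in \S\ref{s2}.

Allard~\cite{Allard} proved that $T$ is a smooth submanifold with boundary near
any point where a tangent cone is a half-space. In codimension one, Hardt and
Simon~\cite{HS} showed that every boundary cone lies in a hyperplane, and hence
splits. This is a main step in their proof that all boundary points of a
minimizing hypersurface are regular. Two-dimensional boundary cones split in
every codimension; see Hirsch and Marini~\cite{HM}.

Much less is known in general. De Lellis, De Philippis, Hirsch and
Massaccesi~\cite{DDHM} proved that the regular boundary points are dense
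in~$\Gamma$. They divide the singular points into \emph{crossings}, where a
current without boundary meets a smooth sheet bounded by~$\Gamma$, and
\emph{genuine} singularities. The genuine singularities in the literature known
to us are of branching type, with flat tangent cones. Branching of this type is
sensitive to the regularity of $\Gamma$: White~\cite{White} showed that classical
least area surfaces have no branch points on a real analytic boundary. For
boundaries of higher multiplicity there is a regularity theory due to Fleschler
and Resende~\cite{FR}, and Fleschler~\cite{Fleschler} constructed a one-sided
singularity, again with a flat tangent cone, on a boundary of multiplicity two.

These works leave open the basic question about cones: \emph{does every
area-minimizing cone with linear boundary of multiplicity one split?} We show
that the answer is no, already in codimension two. Write
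\begin{equation}\label{hopf}
h(x)=\frac{\big(2\,\mathrm{Re}(x_1\bar x_2),\;2\,\mathrm{Im}(x_1\bar x_2),\;
|x_1|^2-|x_2|^2\big)}{|x|^2}\in S^2\subset\R^3,\qquad x\in\C^2\setminus\{0\},
\end{equation}
for the Hopf map. Our main results are the following.

\begin{thm}\label{thm1}
The 5-dimensional cone
$$C=\big\{\big(ry,\rho\,h(y)\big)\,:\,y\in S^3,\ r\ge0,\ \rho\ge0\big\}
\subset\C^2\times\R^3=\R^7$$
is area-minimizing, and its boundary is the 4-plane $\C^2\times\{0\}$ with
multiplicity one. Away from the origin, $C$ is an embedded real analytic
submanifold with boundary. Its link is diffeomorphic to the complement of an open
ball in $\CP^2$, its density at the origin is $3/2$, and it does not split.

Consequently, for every $m\ge5$ and $n\ge m+2$, there is an area-minimizing
$m$-dimensional cone in $\R^n$ with linear boundary of multiplicity one which
does not split.
\end{thm}

\begin{thm}\label{thm2}
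There is a smooth embedding of\/ $\CP^2$ in $\R^7$ which bounds a unique
area-minimizing current, and this current has exactly one singular point. The
point lies on the boundary, and near it the current coincides with~$C$.

For every smooth embedding of\/ $\CP^2$ in $\R^7$, every area-minimizing current
which it bounds has a genuine boundary singularity. More generally, for each
$m\ge5$ there is an isotopy class of closed connected oriented submanifolds
$\Gamma^{m-1}\subset\R^{m+2}$ for which the genuine boundary singularities of
every minimizer form a set of positive $\HH^{m-5}$-measure.
\end{thm}

Thus boundary regularity fails even for generic boundaries. The codimension in
both theorems is the least possible, by~\cite{HS}. We do not decide whether all
boundary cones of dimension 3 or 4 split.

A cone which does not split cannot be calibrated by a constant form
(Proposition~\ref{parallel}). The idea of the proof is therefore to use a
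calibration which is discontinuous along the whole boundary. The hypersurfaces at
constant distance from $\C^k$ in $\C^k\times\R^3$ are K\"ahler manifolds
$\C^k\times S^2$, and we multiply a power of their K\"ahler form by the
differential of the distance. Calibrations are due to Harvey and
Lawson~\cite{HL}, and proving minimality one slice at a time is a method
developed by Lawlor~\cite{Lawlor}.

We construct the calibration in \S\ref{s3} and use it to attach an
area-minimizing current to each complex subvariety of $\C^k\times\CP^1$. In
\S\ref{s4} we apply this to graphs of meromorphic functions and prove Theorems
\ref{thm1} and~\ref{thm2}. Further examples are given in \S\ref{examples}.

\begin{note}
Currents are integer rectifiable, with locally finite mass. We write $\M(T)$ for
the mass of $T$, $\|T\|$ for its mass measure, and $\cur{N}$ for the current of
integration over an oriented submanifold or complex variety~$N$. Submanifolds are
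smooth and embedded. Our reference for standard facts about currents
is~\cite{Federer}.
\end{note}

\section{Area-Minimizing Currents with Boundary}\label{s2}

\begin{dfn}
An $m$-current $T$ in $\R^n$ is \emph{area-minimizing} if $\M(T\res W)\le\M(R)$
whenever $W$ is a bounded Borel set and $R$ is a compactly supported current with
$\p R=\p(T\res W)$.
\end{dfn}

\begin{dfn}
An $m$-form $\varphi$ has \emph{comass at most one} if $\varphi(\xi)\le1$ for all
unit simple $m$-vectors $\xi$. It is a \emph{calibration} if it is also closed. A
current $T$ is \emph{calibrated} by $\varphi$ if its orienting $m$-vector
satisfies $\varphi(\vec T)=1$ at $\|T\|$-almost every point.
\end{dfn}

A current calibrated by a smooth calibration on $\R^n$ is area-minimizing. If two
currents are calibrated by the same form then so is their sum, and their mass
measures add. We shall use Wirtinger's inequality: if $\omega$ is the K\"ahler
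form of a Hermitian vector space then $\omega^d/d!$ has comass at most one, and it
takes the value one on complex $d$-planes.

For the rest of this section, $T$ is an area-minimizing $m$-current in $\R^n$ and
$\p T=\cur\Gamma$ for a properly embedded oriented submanifold~$\Gamma$.

\begin{dfn}[cf.~\cite{DDHM}]\label{split}
A point $p\in\Gamma$ is \emph{regular} if $\spt T$ is contained in an
$m$-dimensional submanifold near~$p$.

We say that $T$ \emph{splits} at $p$ if, in some open neighbourhood $U$ of $p$,
$$T=\cur N+T_1,\qquad \|T\|=\|\cur N\|+\|T_1\|,\qquad \p T_1=0,$$
where $N$ is a properly embedded oriented submanifold of $U$ with boundary
$\Gamma\cap U$. If we can take $T_1=0$ then $p$ is a \emph{one-sided regular
point}. If $T$ does not split at $p$ then $p$ is a \emph{genuine singularity}.
\end{dfn}

Near a regular point, the Constancy Theorem shows that $T$ has multiplicities $q$
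and $q-1$ on the two sides of $\Gamma$, for some integer $q\ge1$. So $T$ splits at
regular points. The set of genuine singularities is closed, and we denote it by
$\mathcal G(T)$. We shall detect it using the following observation.

\begin{lemma}\label{conormal}
The inward unit conormal of $N$ along $\Gamma\cap U$ does not depend on the choice
of splitting. Hence these conormals define a smooth unit normal vector field
$\eta_T$ on $\Gamma\setminus\mathcal G(T)$.
\end{lemma}
\begin{proof}
We may suppose that $U$ is bounded. Let $f_t$ be the flow of a vector field $V$
with compact support in $U$. Since $\p T_1=0$ in $U$, the current
$(f_t)_\#T_1-T_1$ is a cycle with compact support in~$U$. Taking masses in $U$, the
minimality of $T$ gives
$$\M(\cur N)+\M(T_1)=\M(T)\le\M(\cur N)+\M\big((f_t)_\#T_1\big).$$
Thus the first variation of $T_1$ vanishes in $U$. The same argument applied to
$\cur N$, with $V$ supported in $U\setminus\Gamma$, shows that $N$ has zero mean
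curvature. The mass measures add, so the varifold of $T$ is the sum of those of
$N$ and $T_1$. If $\eta$ is the inward conormal of $N$, the Divergence Theorem now
gives
$$\int\dv_TV\,d\|T\|=-\int_\Gamma\langle V,\eta\rangle\,d\HH^{m-1}$$
for all $V$ with compact support in~$U$. The left-hand side depends only on~$T$.
\end{proof}

To motivate the construction in \S\ref{s3}, we show that the usual calibrated
geometries contain no cones of the kind that we seek. The next two regularity
results are used only for this purpose.

\begin{thm}\label{known}
\begin{itemize}
\item[\emph{(a)}] \emph{(\cite{Almgren})} The support of an area-minimizing
$m$-current without boundary in $\R^n$ is a real analytic submanifold outside a
closed set of Hausdorff dimension at most $m-2$.
\item[\emph{(b)}] \emph{(\cite{DDHM})} If $T$ is area-minimizing and
$\p T=\cur\Gamma$, with $\Gamma$ smooth, then the regular points are dense
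in~$\Gamma$.
\end{itemize}
\end{thm}

\begin{prop}\label{parallel}
Suppose that $\Gamma$ is a linear subspace and that $T$ is calibrated by a
constant form. Then $T=\cur H+T_1$, where $H$ is a half-space with boundary
$\Gamma$, $\p T_1=0$ and the mass measures add.
\end{prop}
\begin{proof}
There is a regular boundary point, by Theorem~\ref{known}(b). The tangent plane
$\Pi$ to $T$ at this point is calibrated and contains $\Gamma$. Divide it into
half-spaces $H$ and $H'$ with $\p\cur H=\cur\Gamma=-\p\cur{H'}$. Then
$S=T+\cur{H'}$ is a calibrated cycle whose support contains~$H'$.

Let $\Sigma$ be the singular set of $S$. By Theorem~\ref{known}(a),
$\Pi\setminus\Sigma$ is connected. Consider the points of $\Pi\setminus\Sigma$
which have a neighbourhood in $\Pi$ contained in $\spt S$. They form a non-empty
open set, which is closed in $\Pi\setminus\Sigma$ by analyticity. Hence
$\Pi\subset\spt S$, and $S$ is a positive integer multiple of $\cur\Pi$ near each
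point of $\Pi\setminus\Sigma$. It follows that $T_1=S-\cur\Pi$ is a calibrated
cycle, and $T=\cur H+T_1$.
\end{proof}

\section{A Calibration Singular along the Boundary}\label{s3}

Throughout this section we work on $E=\C^k\times\R^3$ with its Euclidean metric
and coordinates $(x,w)$. We put $\rho=|w|$ and $E^*=\{\rho>0\}$, and identify
$\C^k$ with $\{\rho=0\}$.

The map \eqref{hopf} induces a conformal diffeomorphism $\CP^1\to S^2$, namely the
inverse stereographic projection of $x_1/x_2$. We use it to identify the unit
sphere $S^2$ with $\CP^1$. The round metric is then K\"ahler, and we write $\sigma$
for its K\"ahler form, which has integral $4\pi$.

\subsection{The calibration}

Consider the smooth proper map
$$\Psi:[0,\infty)\times\C^k\times S^2\to E,\qquad
\Psi(\rho,x,\lambda)=(x,\rho\lambda).$$
It restricts to a diffeomorphism from $(0,\infty)\times\C^k\times S^2$ to $E^*$,
under which the Euclidean metric becomes
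$$d\rho^2+|dx|^2+\rho^2g_{S^2}.$$
Let $\omega_0$ be the K\"ahler form of $\C^k$. For an integer $d\ge1$, define forms
on $E^*$ by
\begin{equation}\label{Phi}
\omega=\omega_0+\rho^2\sigma,\qquad \Phi=-\,d\rho\we\frac{\omega^d}{d!}.
\end{equation}
The hyperplane $\ker d\rho$ at a point of $E^*$ is a tangent space to
$\C^k\times S^2$. Its complex structure is independent of $\rho$, the induced
metric is Hermitian, and $\omega$ is the corresponding K\"ahler form.

\begin{lemma}\label{comass}
The form $\Phi$ is a calibration on $E^*$. Every plane which it calibrates
contains $\p_\rho$. If $\xi$ is the unit $2d$-vector of a complex $d$-plane in
$\ker d\rho$, then $\Phi(-\p_\rho\we\xi)=1$.
\end{lemma}
\begin{proof}
We have $d\omega=2\rho\,d\rho\we\sigma$, so $d\rho\we d\omega=0$ and $\Phi$ is
closed. A $(2d+1)$-plane meets $\ker d\rho$ in dimension at least $2d$. Thus any
unit simple $(2d+1)$-vector has the form $e\we\xi$, where $e$ is a unit vector and
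$\xi$ is a unit simple $2d$-vector in $\ker d\rho$. Then
$$\Phi(e\we\xi)=-\,d\rho(e)\cdot\frac{\omega^d}{d!}(\xi).$$
Both factors have absolute value at most one, the second by Wirtinger's
inequality. If the product is one then $e=\pm\p_\rho$. If $e=-\p_\rho$ and $\xi$ is
complex then the product is one.
\end{proof}

The form $\Phi$ is not defined on $\{\rho=0\}$. However, because it is divisible by
$d\rho$, it can be cut off there without ceasing to be closed. Fix a smooth
function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on
$[2,\infty)$.

\begin{lemma}\label{cutoff}
For each $\eps>0$, the form $\Phi_\eps=\chi(\rho/\eps)\Phi$, extended by zero, is a
smooth calibration on~$E$.
\end{lemma}
\begin{proof}
It is smooth, its comass is at most one, and
$d\Phi_\eps=\eps^{-1}\chi'(\rho/\eps)\,d\rho\we\Phi=0$.
\end{proof}

\subsection{Currents ruled by half-lines}

Let $Z\subset\C^k\times\CP^1$ be a closed complex analytic subvariety of pure
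dimension $d$, and let $\pi:\C^k\times\CP^1\to\C^k$ be the projection. By Lelong's
theorem, $\cur Z$ has locally finite mass and $\p\cur Z=0$.

\begin{dfn}\label{TZ}
The \emph{ruled current} of $Z$ is the $(2d+1)$-current in $E$ given by
$$T_Z=-\Psi_\#\big(\cur{(0,\infty)}\times\cur Z\big).$$
\end{dfn}

Its support consists of the points $(x,\rho\lambda)$ with $(x,\lambda)\in Z$ and
$\rho\ge0$. Since $\Psi$ is proper, $\Psi_\#$ commutes with $\p$. The boundary of
the half-line is minus its endpoint, so
\begin{equation}\label{bdry}
\p T_Z=\pi_\#\cur Z,
\end{equation}
which is a current in $\C^k\subset E$.

\begin{thm}\label{minimizing}
The current $T_Z$ is area-minimizing. More precisely, let $W$ be a bounded Borel
set and let $R$ be a compactly supported current with $\p R=\p(T_Z\res W)$. Then
$\M(R)\ge\M(T_Z\res W)$, with equality only if $R=T_Z\res W$.
\end{thm}
\begin{proof}
Put $T=T_Z\res W$. The current $\cur{(0,\infty)}\times\cur Z$ has no mass on
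$\{\rho=0\}$, so neither does~$T$. On $E^*$, the current $T_Z$ is oriented almost
everywhere by $-\p_\rho\we\xi$, where $\xi$ is the complex tangent plane to~$Z$.
Hence $T$ is calibrated by $\Phi$, by Lemma~\ref{comass}.

The form $\Phi_\eps$ is closed on $E$ and so exact, and $R-T$ is a compactly
supported cycle. Thus $T(\Phi_\eps)=R(\Phi_\eps)$. Letting $\eps\to0$ and using
dominated convergence, we obtain
$$\M(T)=\int_{E^*}\Phi(\vec R)\,d\|R\|\le\M(R).$$

Suppose that equality holds. Then $R$ has no mass on $\{\rho=0\}$ and is
calibrated by $\Phi$. By Lemma~\ref{comass}, almost all tangent planes of both $R$
and $T$ contain~$\p_\rho$. Therefore the cycle $S=R-T$ satisfies
$S(\p_\rho\lrcorner\,\beta)=0$ for every $(2d+2)$-form $\beta$ with compact support
in~$E^*$.

Let $\alpha$ be a $(2d+1)$-form with compact support in $E^*$. For $t\ge0$, let
$\alpha_t$ be its push-forward under $\rho\mapsto\rho+t$, extended by zero. Cartan's
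formula gives
$$\frac{d}{dt}S(\alpha_t)
=-S\big(d(\p_\rho\lrcorner\,\alpha_t)\big)-S(\p_\rho\lrcorner\,d\alpha_t)=0.$$
For large $t$ the supports of $\alpha_t$ and $S$ are disjoint, so $S(\alpha)=0$.
Thus $S$ vanishes on $E^*$. As it has no mass on $\{\rho=0\}$, we conclude that
$S=0$.
\end{proof}

\section{Boundary Singularities}\label{s4}

By \eqref{bdry}, the boundary of $T_Z$ is the plane $\C^k$ with multiplicity one
whenever $\pi:Z\to\C^k$ is bimeromorphic. We shall see that the singularities of
$T_Z$ on this plane come from the fibres which $\pi$ collapses.

\subsection{Graphs of meromorphic functions}

Let $P$ and $Q$ be entire functions on $\C^k$ whose common zero set $B$ is empty or
has complex codimension two. Then $g=[P:Q]$ is a holomorphic map from
$\C^k\setminus B$ to $\CP^1=S^2$. Define
$$Z=\big\{(x,[s:t])\in\C^k\times\CP^1\,:\,tP(x)=sQ(x)\big\},$$
and write $T_{P,Q}$ for its ruled current. It has dimension $2k+1$ and codimension
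two.

\begin{thm}\label{mero}
The current $T=T_{P,Q}$ is area-minimizing, and $\p T=\cur{\C^k}$. Moreover:
\begin{itemize}
\item[\emph{(a)}] over $\C^k\setminus B$, it is the current of a real analytic
submanifold with boundary, so every point of $\C^k\setminus B$ is a one-sided
regular point;
\item[\emph{(b)}] $\mathcal G(T)=B$;
\item[\emph{(c)}] if $dP\we dQ$ does not vanish at any point of $B$, then
$T\res E^*$ is the current of a real analytic submanifold of $E^*$.
\end{itemize}
\end{thm}
\begin{proof}
The set $Z$ is the zero locus of a non-zero holomorphic section of a line bundle,
so it has pure dimension $k$. It is the union of the graph of $g$ and
$B\times\CP^1$. The latter set has dimension at most $k-1$, so it is nowhere dense
and of measure zero in $Z$. Hence $\pi_\#\cur Z=\cur{\C^k}$, and the first
assertion follows from \eqref{bdry} and Theorem~\ref{minimizing}.

Over $\C^k\setminus B$, the current $T$ is parameterized by the proper real
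analytic embedding
$$(\C^k\setminus B)\times[0,\infty)\to(\C^k\setminus B)\times\R^3,\qquad
(x,\rho)\mapsto\big(x,\rho\,g(x)\big).$$
This proves (a), and shows that $\eta_T(x)=(0,g(x))$ for $x\notin B$.

Let $p\in B$. If $T$ were to split at $p$, then $g$ would extend continuously to
$p$, by Lemma~\ref{conormal}. But the graph of $g$ is dense in $Z$, so its closure
contains $\{p\}\times\CP^1$. This contradiction proves (b).

Under the hypothesis of (c), the form $t\,dP-s\,dQ$ is non-zero at each point of
$B\times\CP^1$. So $Z$ is a complex manifold, and $\Psi$ maps $(0,\infty)\times Z$
onto a real analytic submanifold of~$E^*$.
\end{proof}

Our first main theorem is the simplest singular case of this result.

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $k=2$, $P=x_1$ and $Q=x_2$. Then $g=h$, $B=\{0\}$, and
\begin{equation}\label{blowup}
Z=\{(x,\lambda)\in\C^2\times\CP^1\,:\,x\in\lambda\}
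\end{equation}
is the total space of the tautological line bundle. The current $T_Z$ is
integration over $C$ with multiplicity one. By Theorem~\ref{mero}, it is
area-minimizing with boundary $\cur{\C^2}$ and does not split at the origin. Parts
(a) and (c) of that theorem show that $C$ is a real analytic submanifold with
boundary where $x\ne0$ or $w\ne0$.

The link $C\cap S^6$ is the image of the unit disc bundle $\{|x|\le1\}\subset Z$
under the diffeomorphism
$$(x,\lambda)\mapsto\Big(\frac{\sin(\pi|x|/2)}{|x|}\,x,\;
\cos(\pi|x|/2)\,\lambda\Big).$$
This disc bundle is diffeomorphic to the complement of an open ball in $\CP^2$.

To find the density, let $Z_r=Z\cap\{|x|<r\}$. Projection to $\C^2$ has degree one,
and the fibres of the projection $Z_r\to\CP^1$ are flat discs of radius~$r$. So, for
fixed $\rho$,
$$\int_{Z_r}\frac{\omega^2}{2}
=\int_{Z_r}\frac{\omega_0^2}{2}+\rho^2\int_{Z_r}\sigma\we\omega_0
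=\frac{\pi^2r^4}{2}+4\pi^2\rho^2r^2.$$
The mass of $C$ in the unit ball is therefore
$$\int_0^1\Big(\frac{\pi^2}{2}(1-\rho^2)^2+4\pi^2\rho^2(1-\rho^2)\Big)d\rho
=\frac{12\pi^2}{15}.$$
The unit 5-ball has volume $8\pi^2/15$, so the density is $3/2$.

Finally, a minimizing current remains minimizing when it is multiplied by a
Euclidean space or included in a larger one. Thus $C\times\R^{m-5}\subset\R^n$ is
area-minimizing for $n\ge m+2$. Its conormal is still given by $h$, which has no
limit at the origin, so it does not split there.
\end{proof}

\begin{remarks}
The hypersurface $\rho=\frac{\sqrt5}{2}r$ in $C$ is the cone of Lawson and
Osserman~\cite{LO}, which is coassociative~\cite{HL}. If $\C^2$ is replaced by $\R^2$
in the definition of $C$, one obtains the cone over a minimal M\"obius band in $S^3$,
which is half of a Klein bottle found by Lawson~\cite{Lawson}. There is also an
analogue of Theorem~\ref{thm1} for harmonic maps: Coron and Gulliver~\cite{CG}
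proved that $h$ minimizes energy among maps from the 4-ball to $S^2$ with the same
boundary values.
\end{remarks}

\subsection{Varying the boundary}

In this subsection we prove Theorem~\ref{thm2}. We begin by cutting a piece with
smooth closed boundary out of~$C$.

\begin{prop}\label{compact}
There is a submanifold $\Gamma_0\subset\R^7$, diffeomorphic to $\CP^2$ and
containing the origin, which bounds a unique compactly supported area-minimizing
current $T_0$. This current coincides with $C$ near the origin, and is the current
of a submanifold with boundary elsewhere.
\end{prop}
\begin{proof}
Let $K$ be the region in the $(r,\rho)$-plane obtained from the rectangle
$[-2,2]\times[0,2]$ by smoothly rounding its corners inside $\{|r|>1\}$,
symmetrically in~$r$. With $Z$ as in \eqref{blowup}, put
$$T_0=T_Z\res\{(x,w):(|x|,|w|)\in K\}$$
and
$$\Gamma_0=\big\{\big(ry,\rho\,h(y)\big)\,:\,y\in S^3,\ (r,\rho)\in\p K,\
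r\ge0\big\}.$$

The map $(r,\rho,y)\mapsto(ry,\rho\,h(y))$ embeds $(0,\infty)\times\R\times S^3$ in
$\R^7$, so $\Gamma_0$ is smooth where $x\neq0$. The part of $\Gamma_0$ with $|x|\le1$
has two components. One is the unit ball in $\C^2$, and the other is the image under
$\Psi(2,\cdot\,)$ of the unit disc bundle in~$Z$. The rest of $\Gamma_0$ is the
product of $S^3$ with an interval, which joins the boundaries of these two
components by the identity of $S^3$. Hence $\Gamma_0$ is a submanifold
diffeomorphic to $\CP^2$.

Up to orientation, $T_0$ is the push-forward under $\Psi$ of the compact manifold
with boundary
$$\{(\rho,x,\lambda)\in[0,\infty)\times Z\,:\,(|x|,\rho)\in K\}.$$
The map $\Psi$ collapses the 2-sphere $\{\rho=0,\ x=0\}$ to the origin, embeds its
complement, and takes the boundary onto $\Gamma_0$. Thus $\p T_0=\cur{\Gamma_0}$ for
a suitable orientation, and $T_0$ is smooth away from the origin. It is the unique
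minimizer by Theorem~\ref{minimizing}.
\end{proof}

No deformation of $\Gamma_0$ can remove this singularity or move it into the
interior. The reason is a classical obstruction to the existence of normal vector
fields.

\begin{thm}\label{persist}
Let $X$ be a closed connected oriented 4-manifold whose intersection form is
non-zero and positive definite, and let $Y$ be a closed oriented manifold of
dimension $m-5\ge0$. Let $\Gamma$ be the image of any embedding of $X\times Y$ in
$\R^{m+2}$, and let $T$ be an area-minimizing current with $\p T=\cur\Gamma$. Then
$\mathcal G(T)$ meets $X\times\{y\}$ for every $y\in Y$. In particular,
$\HH^{m-5}(\mathcal G(T))>0$.
\end{thm}
\begin{proof}
Let $\nu$ be the restriction to $X\times\{y\}$ of the normal bundle of $\Gamma$. It
is oriented of rank three, and $TX\oplus\nu$ is stably trivial. By the Whitney sum
formula and the Signature Theorem~\cite{MS},
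$$\langle p_1(\nu),[X]\rangle=-\langle p_1(X),[X]\rangle=-3\,b^2(X)<0.$$
Suppose that $\mathcal G(T)$ does not meet $X\times\{y\}$. Then Lemma~\ref{conormal}
provides a unit section of $\nu$, so $\nu\cong\R\oplus L$ for an oriented 2-plane
bundle $L$. Hence $p_1(\nu)=e(L)^2$, which is non-negative on $[X]$ because the
intersection form is positive definite. This is a contradiction.

The projection $\Gamma\to Y$ is Lipschitz for any Riemannian metric on $Y$, and we
have shown that it maps $\mathcal G(T)$ onto $Y$. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The first part is Proposition~\ref{compact}. For the rest, apply
Theorem~\ref{persist} with $X=\CP^2$, taking $Y$ to be a point if $m=5$ and
$Y=S^{m-5}$ if $m\ge6$. In the latter case $\R^7\times S^{m-5}$ is diffeomorphic to
an open subset of $\R^{m+2}$, so $\Gamma_0\times S^{m-5}$ provides the required
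isotopy class.
\end{proof}

\begin{remarks}
The use of a characteristic class to force a boundary singularity has a precedent
for chains modulo two. There one uses the normal Euler number of a non-orientable
surface in $\R^4$, an observation which we believe is due to White.

For integral currents, $m=5$ is the first dimension in which such an argument can
apply. Indeed, the normal bundle of a closed oriented submanifold of $\R^n$ has
zero Euler class. If the submanifold has dimension at most three and codimension at
least two, it therefore has a nowhere vanishing normal field.
\end{remarks}

\subsection{Examples}\label{examples}

We end with some other currents given by Theorem~\ref{minimizing}. We shall use two
elementary facts. First, dilating $T_Z$ has the same effect as dilating $Z$ in the
$\C^k$ factor. Second, if holomorphic sections converge locally uniformly to a
non-zero section then their divisors converge as currents, and hence so do the
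associated ruled currents, counted with multiplicity.

\begin{ex}[A family of cones]\label{family}
For $0<a\le1$, let $C_a=T_{x_1,ax_2}$. By Theorem~\ref{mero}, this is an
area-minimizing cone in $\R^7$ with boundary $\cur{\C^2}$ and an isolated genuine
singularity.

Its conormal $g_a$ is the composition of $h$ with the M\"obius transformation
$\zeta\mapsto\zeta/a$, whose largest conformal factor on $S^2$ is $1/a$. So the
maximum over $S^3$ of the operator norm of $dg_a$ is $2/a$. This number is
unchanged by isometries of $\R^7$, and hence no two of the cones $C_a$ are
congruent.

As $a\to0$, the varieties $\{tx_1=asx_2\}$ converge to $\{t=0\}\cup\{x_1=0\}$. Thus
$C_a$ converges to the sum $C_0$ of a half-space and the 5-plane $\{x_1=0\}$. A cone
which splits can therefore be a limit of cones which do not.
\end{ex}

\begin{ex}[A genuine singularity with a split tangent cone]
The current $T_{x_1,x_2^2}$ has a genuine singularity at the origin, and all its other
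boundary points are one-sided regular. Its dilation by $1/\eps$ is
$T_{x_1,\eps x_2^2}$. So its tangent cone at the origin is the cone $C_0$ of
Example~\ref{family}. Hence crossings cannot be recognized from their tangent
cones, even when the boundary is linear and the cone has multiplicity one.
\end{ex}

\begin{ex}[Prescribed singular sets]
Let $B\subset\C^2$ be a finite set. Choose unitary coordinates in which its points
$(a_j,b_j)$ have distinct first coordinates, and a polynomial $f$ with $f(a_j)=b_j$.
Put $P=\prod_j(x_1-a_j)$ and $Q=x_2-f(x_1)$. Then $dP\we dQ\neq0$ on $B$. So
$T_{P,Q}$ is an area-minimizing current in $\R^7$ with boundary $\cur{\C^2}$, it has
no interior singularities, and its boundary singular set is exactly~$B$.
\end{ex}

\begin{ex}[Boundaries of higher multiplicity]
For $q\ge2$, let
$$Z=\{(x,[s:t])\in\C\times\CP^1\,:\,xt^q=s^q\}.$$
Then $T_Z$ is an area-minimizing 3-current in $\R^5$ with boundary $q\cur\C$, and it
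is smooth in the interior. Near a boundary point $x\ne0$ it consists of $q$ sheets
with distinct conormals, which are permuted cyclically as $x$ goes around the
origin. Its tangent cone at the origin is a half-space of multiplicity~$q$. For
$q=2$ this gives an explicit model of the kind of one-sided singularity first
constructed, by a different method, by Fleschler~\cite{Fleschler}.
\end{ex}

\end{document}
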